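\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathcal{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Ho}{\mathcal{H}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\UML}{\mathcal{UML}}
\newcommand{\That}{\widehat{\mathcal{T}}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Non-compactness of the HHS boundary and\\ convergence of Teichm\"uller geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that attaching the hierarchically hyperbolic space (HHS) boundary to Teichm\"uller space, or to the mapping class group, does not produce a compact Hausdorff space, contrary to a theorem of Durham, Hagen, and Sisto. No change of topology that keeps two basic convergence properties can repair this. In particular, the HHS boundary of Teichm\"uller space is not a sphere. We then construct a metrizable compactification of Teichm\"uller space that is invariant under quasi-isometries, contains the boundary of the curve graph, and in which every Teichm\"uller geodesic ray converges.
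\end{abstract}

\section{Introduction}\label{sec:intro}

Fix a closed, connected, orientable surface $S$ of genus $g\geq 2$. We write $\T(S)$ for its Teichm\"uller space with the Teichm\"uller metric $d$, and $\Mod(S)$ for its mapping class group. A proper, geodesic, Gromov hyperbolic space has a metrizable compactification in which every geodesic ray converges and on whose boundary all quasi-isometries act. Since $\T(S)$ is not hyperbolic \cite{MW}, it is natural to ask how much of this picture survives.

The HHS boundary of Durham, Hagen, and Sisto \cite{DHS} was designed as an answer. For $\X=\T(S)$ or $\X=\Mod(S)$, it is a space $\partial\X$ assembled from the Gromov boundaries of the hyperbolic spaces associated to the subsurfaces of $S$. According to \cite[Section 2 and Theorem 3.4]{DHS}, the space $\X\cup\partial\X$ is compact and Hausdorff. The introduction of \cite{DHS} goes on to propose that $\partial\T(S)$ is a sphere, obtained from the sphere $\PML(S)$ of projective measured laminations by collapsing simplices of measures, and it asks for the limit sets of Teichm\"uller geodesics. Mousley \cite{Mou} showed that in genus $3$ the closure of any path in a $2$-simplex occurs as such a limit set.

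Our first result is that a compactification of this kind cannot exist. Let $\pi_S$ be the projection from $\X$ to the curve graph $\C(S)$, and let $D_\alpha$ be the Dehn twist about a curve $\alpha$. Consider the following properties of a map $f$ from $\X$ to a topological space $Z$.
\begin{itemize}
\item[(C)] The sequence $f(x_n)$ converges whenever $\pi_S(x_n)$ converges to a point of $\partial\C(S)$.
\item[(D)] For each curve $\alpha$ there is a point $p(\alpha)\in Z$ such that
\[f(D_\alpha^nD_\gamma^{m_n}x)\longrightarrow p(\alpha)\quad\text{as } n\to\infty,\]
for every $x\in\X$, every curve $\gamma$ crossing $\alpha$, and all integers $m_n\geq0$.
\end{itemize}
The inclusion of $\X$ in $\X\cup\partial\X$ has both properties, and there the points $p(\alpha)$ are distinct (Lemma \ref{lem:DHSconv}).

\begin{theorem}\label{thm:nogo}
Let $\X$ be $\T(S)$ or $\Mod(S)$, and let $f$ be any map from $\X$ to a regular Hausdorff space. If $f$ satisfies \textup{(C)} and \textup{(D)}, then all the limits in \textup{(C)} and \textup{(D)} are the same point.
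\end{theorem}

Compact Hausdorff spaces and metrizable spaces are regular. So Theorem \ref{thm:nogo} excludes every compact Hausdorff topology on the set $\X\cup\partial\X$ that gives these two kinds of sequences their intended limits. The same argument applies to the boundary by itself, and it settles the sphere problem of \cite{DHS} in the negative.

\begin{corollary}\label{cor:sphere}
Neither $\partial\T(S)$ nor $\partial\Mod(S)$ is metrizable, and neither is a compact Hausdorff space. In particular, $\partial\T(S)$ is not a sphere. Moreover, a continuous map from $\PML(S)$ to a Hausdorff space that collapses the simplex of measures on each ending lamination of $S$ is constant.
\end{corollary}

With the topology of \cite{DHS}, the failure of compactness can be seen along a single geodesic.

\begin{theorem}\label{thm:empty}
If $S$ has genus $3$, there is a Teichm\"uller geodesic ray whose limit set in $\partial\T(S)$ is empty.
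\end{theorem}

Our second main result is that, once (D) is given up, $\T(S)$ does have a compactification with the properties listed in the first paragraph. Let $\UML(S)$ be the set of supports of nonzero measured laminations. It contains $\partial\C(Y)$ for every non-annular subsurface $Y$.

\begin{theorem}\label{thm:compact}
There exist a compact metrizable space $\That=\T(S)\sqcup\B$, containing $\T(S)$ as a dense open subset, and an injection $e\colon\UML(S)\to\B$ with the following properties.
\begin{enumerate}
\item Every Teichm\"uller geodesic ray converges in $\That$. If its vertical foliation has support $\Lambda$, then its limit is $e(\Lambda)$.
\item If $X_n\to b\in\B$ and $d(X_n,X_n')$ is bounded, or merely $o(d(X_1,X_n))$, then $X_n'\to b$.
\item The action of the extended mapping class group extends continuously to $\That$, and $e$ is equivariant. Every quasi-isometry $\psi$ of $\T(S)$ induces a homeomorphism $\partial\psi$ of $\B$ such that $\psi(X_n)\to\partial\psi(b)$ whenever $X_n\to b\in\B$.
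\item For every non-annular $Y$, the map $e$ restricts to a topological embedding of $\partial\C(Y)$. For $\lambda\in\partial\C(S)$, we have $X_n\to e(\lambda)$ if and only if $\pi_S(X_n)\to\lambda$.
\item Every pseudo-Anosov mapping class acts on $\That$ with north--south dynamics.
\end{enumerate}
\end{theorem}

The space $\That$ depends on choices. We do not describe the points of $\B$ outside the image of $e$, and we do not claim that $\That$ is a ball.

The classical compactifications do not combine properties 1--3. Kerckhoff \cite{Ker} proved that the action of $\Mod(S)$ does not extend to the compactification by rays from a basepoint. In Thurston's compactification the action extends, but rays need not converge \cite{Len,LLR,LMR}. The closest result to Theorem \ref{thm:compact} is due to Walsh \cite{Wal}, who showed that all rays converge in the Gardiner--Masur compactification. There, however, rays at bounded distance can have different limits, so quasi-isometries do not extend.

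For $\Mod(S)$, other boundaries have been introduced by Durham, Minsky, and Sisto \cite{DMS} and by Hamenst\"adt \cite{Ham}. The latter is a different topology on the set $\partial\Mod(S)$. We do not analyze these constructions, but by Theorem \ref{thm:nogo}, any Hausdorff compactification that separates two Dehn twist directions must violate (C) or (D). The published correction \cite{DHS2} to \cite{DHS} concerns an unrelated lemma. We make no claim against the group-theoretic applications in \cite{DHS}, some of which have been given direct proofs \cite{PS}.

\medskip
\noindent\textbf{Strategy for proving Theorems \ref{thm:nogo} and \ref{thm:compact}:} Start with disjoint curves $\alpha$ and $\beta$. By (D), we can replace $\alpha$ with a curve $D_\alpha^n\gamma$ that is still disjoint from $\beta$, while barely moving $p(\alpha)$. We can then do the same to $\beta$, and so on. A Baire category argument shows that these moves can carry the pair to a point of $\partial\C(S)$, and then (C) forces $p(\alpha)=p(\beta)$. Iterated twisting of this sort is the mechanism behind the non-uniquely ergodic laminations of Gabai \cite{Gab} and of Leininger, Lenzhen, and Rafi \cite{LLR}.

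To build $\That$, we enumerate the curves of $S$. For each $X\in\T(S)$ and each non-annular subsurface $Y$, we record the first curve of $Y$ whose extremal length in $X$ is at most $e^{d(o,X)}$, where $o$ is a basepoint. These records converge along every ray, and even in a cone of linear width around it. The cone leaves room to smooth them into slowly oscillating functions, which we use as coordinates. The smoothing formula is a variant of McShane's \cite{McS}. Compactifying by slowly oscillating functions is due to Higson (see \cite{Roe}), and the sublinear version is due to Dranishnikov and Smith \cite{DS}.

\medskip
Section \ref{sec:background} collects definitions and known results. Section \ref{sec:obstruction} proves Theorem \ref{thm:nogo} and Corollary \ref{cor:sphere}, and Section \ref{sec:empty} proves Theorem \ref{thm:empty}. Section \ref{sec:compact}, which does not depend on the two before it, proves Theorem \ref{thm:compact}.

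\section{Background}\label{sec:background}

\noindent\textbf{Notation:} A \emph{curve} is an isotopy class of essential simple closed curves. Subsurfaces are connected, essential, and not pairs of pants. They include $S$ and the annulus $Y_\alpha$ about each curve $\alpha$. Two curves or subsurfaces are \emph{disjoint} if they are distinct and have disjoint representatives. Constants implicit in $O(\cdot)$ may depend on the ray or sequence under discussion, but not on its parameter.

\subsection{Laminations and curve graphs}

We identify measured foliations with measured laminations, and write $|\nu|$ for the support of $\nu$. Two measured laminations \emph{cross} if their intersection number $i(\cdot,\cdot)$ is positive. This depends only on their supports. If a curve $\gamma$ crosses $\alpha$, then $D_\alpha^n\gamma\to\alpha$ in $\PML(S)$.

Let $Y$ be non-annular. We write $\C(Y)$ for its curve graph, which is Gromov hyperbolic \cite{MM1}, and $\C^0(Y)$ for the set of non-peripheral curves in $Y$. The projective measured laminations supported in the interior of $Y$ form a compact set $\PML(Y)\subseteq\PML(S)$. An \emph{ending lamination of $Y$} is the support of an element of $\PML(Y)$ that crosses every curve in $\C^0(Y)$. Ending laminations are minimal. We use two standard facts.
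\begin{itemize}
\item[(L1)] Each component of the support of a measured lamination is a curve or an ending lamination of a unique subsurface.
\item[(L2)] Suppose $\Lambda\in\UML(S)$ does not cross an ending lamination $\lambda$ of $Y$. Then either $\lambda$ is a component of $\Lambda$, or $\Lambda$ misses the interior of $Y$. In both cases $\Lambda$ does not cross $\partial Y$. If $Y=S$, then $\Lambda=\lambda$.
\end{itemize}

\begin{theorem}[Klarreich \cite{Kla}]\label{thm:klarreich}
The boundary $\partial\C(Y)$ is the set of ending laminations of $Y$. A sequence in $\C^0(Y)$ converges to $\lambda\in\partial\C(Y)$ if and only if each of its accumulation points in $\PML(Y)$ has support $\lambda$.
\end{theorem}

The space $\C^0(Y)\cup\partial\C(Y)$ is separable and metrizable.

For any subsurface $W$, annular or not, $\pi_W$ denotes the subsurface projection to $\C(W)$ of \cite{MM2}. The twist $D_\alpha$ acts on the quasi-line $\C(Y_\alpha)$ with positive translation length. If $\mu$ is a finite set of curves, then $\diam\pi_W(\mu)$ is bounded in terms of intersection numbers, hence independently of $W$.

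\subsection{Extremal length and Teichm\"uller geodesics}

We write $\Ext_X$ and $\Hyp_X$ for extremal and hyperbolic length in $X\in\T(S)$. Extremal length extends to a continuous function on measured laminations, homogeneous of degree $2$, and $\{\nu:\Ext_X(\nu)=1\}$ is a copy of $\PML(S)$. By \cite{Ker} and \cite{Min93} respectively,
\begin{align}
\Ext_{X'}(\nu)&\leq e^{2d(X,X')}\Ext_X(\nu),\label{eq:kerckhoff}\\
i(\nu,\nu')^2&\leq\Ext_X(\nu)\Ext_X(\nu').\label{eq:minsky}
\end{align}
Maskit's inequalities \cite{Mas} show that an upper bound on either of $\Ext_X(\gamma)$ and $\Hyp_X(\gamma)$ gives an upper bound on the other. With Bers' theorem for bordered surfaces \cite[Chapter 5]{Bus}, they give the following.

\begin{theorem}\label{thm:bers}
For each $L$ there is $L'=L'(L,S)$ with this property. If $Y$ is non-annular and its boundary curves, if any, have extremal length at most $L$ in $X$, then some curve in $\C^0(Y)$ has extremal length at most $L'$ in $X$.
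\end{theorem}

A unit area quadratic differential $q$ on $X_0$ determines a geodesic ray $(X_t,q_t)_{t\geq0}$. The natural coordinates of $q_t$ are $e^tx+ie^{-t}y$, where $x+iy$ are those of $q$. The vertical foliation $F$ of $q$ satisfies
\begin{equation}\label{eq:vertical}
\Ext_{X_t}(F)=e^{-2t}.
\end{equation}
Let $\ell_q$ denote flat length.

\begin{theorem}[Minsky {\cite[Theorems 4.5 and 4.6]{Min92}}, Rafi {\cite[Lemma 3.6]{Raf}}]\label{thm:expanding}
There are constants $\epsilon_0,A>0$ depending only on $S$ with this property. If $q$ is a unit area quadratic differential on $X$, and $\gamma$ is a curve with $\Ext_X(\gamma)\leq\epsilon_0$ that is not the core of a flat cylinder, then
\[\frac1{\Ext_X(\gamma)}\leq 2A\log\frac1{\ell_q(\gamma)}+A.\]
\end{theorem}

The cited results give the bound $A\log(w/\ell_q(\gamma))+A$, where $w$ is the width of an expanding annulus about $\gamma$. That annulus has area at least $w\,\ell_q(\gamma)$, so $w\leq1/\ell_q(\gamma)$, which gives the form above.

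\subsection{The HHS boundary}\label{sec:HHS}

Each $x\in\X$ determines a marking $\mu_x$. For $\X=\Mod(S)$ it is the translate of a fixed marking, and for $\X=\T(S)$ it is a short marking, which contains a curve of least extremal length. We set $\pi_W(x)=\pi_W(\mu_x)$.

For $\X=\T(S)$, each $\C(Y_\alpha)$ is then replaced by the combinatorial horoball $\Ho_\alpha$ over it (see \cite[Section 2]{Mou}). A point $X$ projects to $\Ho_\alpha$ above $\pi_{Y_\alpha}(\mu_X)$, at height $\max\{0,-\log\Ext_X(\alpha)\}$ up to a uniform error. Curves project at height $0$. We write $d_W$ for the distance between projections in the space associated to $W$.

A point of $\partial\X$ is a formal sum $p=\sum c_Y\lambda_Y$ over a set of pairwise disjoint subsurfaces, called its \emph{support}. Here $c_Y>0$, $\sum c_Y=1$, and $\lambda_Y$ lies in the Gromov boundary of the space associated to $Y$. We let $p_\alpha$ be the point with support $\{Y_\alpha\}$ given by positive twisting about $\alpha$.

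Fix a basepoint $x_0$. Given $\epsilon>0$ and neighborhoods $U_Y$ of the points $\lambda_Y$, a \emph{basic set} $\mathcal N$ centered at $p$ is defined in \cite[Section 2]{DHS}; see also \cite[Section 3]{ABR}. A point $x\in\X$ lies in $\mathcal N$ when the following hold for all $Y,Y'$ in the support of $p$:
\begin{itemize}
\item[(N1)] $\pi_Y(x)\subseteq U_Y$;
\item[(N2)] $\left|\dfrac{d_Y(x_0,x)}{d_{Y'}(x_0,x)}-\dfrac{c_Y}{c_{Y'}}\right|<\epsilon$;
\item[(N3)] $d_W(x_0,x)<\epsilon\, d_Y(x_0,x)$ for every $W$ disjoint from all members of the support.
\end{itemize}
We need only one case of the definition for boundary points. Suppose $p$ has support $\{Y\}$ and the curve $\gamma$ has nonempty projection to $Y$. Then $p_\gamma\in\mathcal N$ if (N1) and (N3) hold with $\gamma$ in place of $x$, where $W$ is restricted to subsurfaces to which $\gamma$ projects.

The basic sets centered at $p$ serve as a neighborhood basis at $p$. Section \ref{sec:obstruction} uses only that every neighborhood of $p$ contains such a set. Section \ref{sec:empty} uses only that every such set is a neighborhood of $p$.

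\section{An obstruction to compactness}\label{sec:obstruction}

We begin with the combinatorial part of the argument, which says that large twists can steer a pair of disjoint curves to infinity in $\C(S)$.

\begin{lemma}\label{lem:steer}
Let $P$ be a nonempty set of ordered pairs of disjoint curves. Suppose that for every $(\alpha,\beta)\in P$ and every curve $\gamma$:
\begin{itemize}
\item if $\gamma$ crosses $\alpha$ and is disjoint from $\beta$, then $(D_\alpha^n\gamma,\beta)\in P$ for all large $n$;
\item if $\gamma$ crosses $\beta$ and is disjoint from $\alpha$, then $(\alpha,D_\beta^n\gamma)\in P$ for all large $n$.
\end{itemize}
Then there are pairs $(\alpha_k,\beta_k)\in P$ such that $\alpha_k$ and $\beta_k$ converge to the same point of $\partial\C(S)$.
\end{lemma}

\begin{proof}
Let $A$ be the set of first entries of pairs in $P$, and let $\overline A$ be its closure in $\PML(S)$. For a curve $\delta$, the set
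\[O_\delta=\{\nu\in\overline A:\nu\text{ crosses }\delta\}\]
is open in $\overline A$. We claim that it is dense. It suffices to take $(\alpha,\beta)\in P$ with $i(\alpha,\delta)=0$ and to approximate $\alpha$ by elements of $O_\delta$.

Let $W$ be the component of $S\setminus\beta$ containing $\alpha$. We first arrange, without changing $\alpha$, that $\pi_W(\delta)\neq\emptyset$. If this projection is empty, then $\delta=\beta$ or $\delta$ lies in the other component of $S\setminus\beta$. In either case $\beta$ and $\delta$ are non-peripheral curves in the same component $W'$ of $S\setminus\alpha$. Choose $\gamma'\in\C^0(W')$ crossing both; any curve close enough in $\PML(W')$ to a measure on an ending lamination will do. For large $n$, the curve $\beta'=D_\beta^n\gamma'$ satisfies $(\alpha,\beta')\in P$. It crosses $\delta$, because $D_\beta$ fixes $\delta$. Hence $\delta$ has nonempty projection to each component of $S\setminus\beta'$, and we replace $\beta$ by $\beta'$.

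Now choose, in the same way, $\gamma\in\C^0(W)$ crossing both $\alpha$ and $\delta$. The curves $D_\alpha^n\gamma$ lie in $A$ for large $n$, and they cross $\delta$ because $D_\alpha$ fixes $\delta$. They converge to $\alpha$ in $\PML(S)$, which proves the claim.

There are countably many curves, so Baire's theorem gives $\nu\in\overline A$ that crosses all of them. Then $|\nu|$ is an ending lamination of $S$. Choose $(\alpha_k,\beta_k)\in P$ with $\alpha_k\to\nu$ in $\PML(S)$. By Theorem \ref{thm:klarreich}, $\alpha_k\to|\nu|$ in $\C(S)\cup\partial\C(S)$. Since $\beta_k$ is adjacent to $\alpha_k$, it has the same limit.
\end{proof}

\begin{lemma}\label{lem:constant}
Let $p$ be a map from $\C^0(S)$ to a regular Hausdorff space such that
\begin{enumerate}
\item $p(D_\alpha^n\gamma)\to p(\alpha)$ whenever $\gamma$ crosses $\alpha$, and
\item $p(\alpha_k)$ converges whenever $\alpha_k$ converges to a point of $\partial\C(S)$.
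\end{enumerate}
Then $p$ is constant.
\end{lemma}

\begin{proof}
Suppose not. Since $\C(S)$ is connected, $p$ takes different values on two disjoint curves. By regularity, these values have open neighborhoods $U$ and $V$ with disjoint closures. Let $P$ be the set of pairs $(\alpha,\beta)$ of disjoint curves with $p(\alpha)\in U$ and $p(\beta)\in V$. By hypothesis 1, Lemma \ref{lem:steer} applies to $P$. It gives a sequence $\alpha_1,\beta_1,\alpha_2,\beta_2,\ldots$ that converges to a point of $\partial\C(S)$. By hypothesis 2 the image of this sequence converges. Its limit lies in $\overline U\cap\overline V$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nogo}]
We verify the hypotheses of Lemma \ref{lem:constant} for the map $p$ in (D). Taking $m_n=0$ shows that
\begin{equation}\label{eq:orbit}
p(\alpha)=\lim_{n\to\infty}f(D_\alpha^nx)\quad\text{for every curve $\alpha$ and every }x\in\X.
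\end{equation}

Let $\gamma$ cross $\alpha$, put $\gamma_n=D_\alpha^n\gamma$, and fix $x\in\X$. Since $D_{\gamma_n}^mD_\alpha^n=D_\alpha^nD_\gamma^m$, applying (\ref{eq:orbit}) to the curve $\gamma_n$ and the point $D_\alpha^nx$ gives
\[p(\gamma_n)=\lim_{m\to\infty}f(D_\alpha^nD_\gamma^mx).\]
Let $K$ be a closed neighborhood of $p(\alpha)$. The sequence $m_n$ in (D) is arbitrary, so there is $N$ such that $f(D_\alpha^nD_\gamma^mx)\in K$ for all $n\geq N$ and all $m\geq0$. Thus $p(\gamma_n)\in K$ for $n\geq N$. Closed neighborhoods form a neighborhood basis in a regular space, so $p(\gamma_n)\to p(\alpha)$.

Next let $\alpha_k\to\lambda\in\partial\C(S)$. Interleaving sequences shows that the limit in (C) depends only on $\lambda$; call it $z$. If $p(\alpha_k)\not\to z$, then after passing to a subsequence, the points $p(\alpha_k)$ miss a closed neighborhood $K$ of $z$. Choose $y_k\in\X$ with $\pi_S(y_k)$ uniformly close to $\alpha_k$. By (\ref{eq:orbit}) there is $m_k$ such that $x_k=D_{\alpha_k}^{m_k}y_k$ has $f(x_k)\notin K$. Since $D_{\alpha_k}$ fixes $\alpha_k$, the projection $\pi_S(x_k)$ is still uniformly close to $\alpha_k$. So (C) gives $f(x_k)\to z$, a contradiction. Hence $p(\alpha_k)\to z$.

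By Lemma \ref{lem:constant}, $p$ is constant. By the last paragraph, every limit in (C) equals this constant.
\end{proof}

It remains to check that the HHS topology has the convergence properties we have used.

\begin{lemma}\label{lem:DHSconv}
The following hold in $\X\cup\partial\X$.
\begin{enumerate}
\item Let $\lambda\in\partial\C(S)$. If $\pi_S(x_n)\to\lambda$, then $x_n\to\lambda$. If curves $\alpha_n$ converge to $\lambda$, then $p_{\alpha_n}\to\lambda$.
\item Let $\gamma$ cross $\alpha$. Then $D_\alpha^nD_\gamma^{m_n}x\to p_\alpha$ for all $x\in\X$ and $m_n\geq0$, and $p_{D_\alpha^n\gamma}\to p_\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a point with support $\{S\}$, conditions (N2) and (N3) hold trivially. This gives statement 1.

For statement 2, let $\mu$ be a finite set of curves and $\delta$ a curve. We claim that there is $M$ with
\begin{equation}\label{eq:twist}
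\diam_{\C(W)}\pi_W(\mu\cup D_\delta^m\mu)\leq M\quad\text{for all $m$ and all }W\neq Y_\delta.
\end{equation}
Let $\mu'$ consist of $\delta$ and finitely many curves that fill the components of $S\setminus\delta$. It is fixed by $D_\delta$ and has nonempty projection to every $W\neq Y_\delta$. All projections of $\mu\cup\mu'$ have diameter at most some $M_0$. By equivariance the same holds for $D_\delta^m\mu\cup\mu'$. So (\ref{eq:twist}) holds with $M=2M_0$.

Put $x_n=D_\alpha^nD_\gamma^{m_n}x$ and $\gamma_n=D_\alpha^n\gamma$. By (\ref{eq:twist}) and equivariance, $d_W(x,D_\alpha^nx)$ is uniformly bounded for $W\neq Y_\alpha$, and $d_W(D_\alpha^nx,x_n)$ is uniformly bounded for $W\neq Y_{\gamma_n}$. This is also true in the horoballs, because heights are uniformly bounded on a single $\Mod(S)$-orbit.

Taking $W=Y_\alpha$ in the second bound shows that $\pi_{Y_\alpha}(x_n)\to p_\alpha$. This gives (N1), and also $d_{Y_\alpha}(x_0,x_n)\to\infty$. A subsurface $W$ disjoint from $Y_\alpha$ is neither $Y_\alpha$ nor $Y_{\gamma_n}$. So $d_W(x_0,x_n)$ is bounded independently of $W$ and $n$, and (N3) holds for large $n$. Condition (N2) is trivial. Thus $x_n\to p_\alpha$.

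Likewise $\pi_{Y_\alpha}(\gamma_n)\to p_\alpha$, while (\ref{eq:twist}) with $\mu=\mu_{x_0}\cup\{\gamma\}$ bounds $d_W(x_0,\gamma_n)$ uniformly for $W\neq Y_\alpha$. Thus $p_{\gamma_n}\to p_\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sphere}]
The map $\alpha\mapsto p_\alpha$ is injective, and by Lemma \ref{lem:DHSconv} it satisfies hypotheses 1 and 2 of Lemma \ref{lem:constant}. So $\partial\X$ is not a regular Hausdorff space, which gives the first two statements.

Let $h$ be a map as in the last statement. Its image is compact Hausdorff, hence regular. The restriction of $h$ to curves satisfies hypothesis 1 of Lemma \ref{lem:constant} by continuity. It satisfies hypothesis 2 by Theorem \ref{thm:klarreich} and the compactness of $\PML(S)$. So $h$ is constant on the set of curves, which is dense.
\end{proof}

\begin{remark}
The convergence criterion in \cite[Section 2.4]{Mou} differs slightly from (N3). It tests all subsurfaces $W$ outside the support, but one at a time. Properties (C) and (D) hold for that criterion too. For (C), each fixed proper $W$ has bounded projection by the bounded geodesic image theorem \cite{MM2}. For (D), a fixed $W$ equals $Y_{\gamma_n}$ for at most one $n$. So Theorem \ref{thm:nogo} applies to both versions. Theorem \ref{thm:empty} uses the uniformity in $W$ of the original condition (N3).
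\end{remark}

\section{A Teichm\"uller geodesic with empty limit set}\label{sec:empty}

In this section $S$ has genus $3$, and we use the rays studied in \cite{LMR,Mou}. For $i=0,1,2$, take an irrational number $\theta_i=[0;a^i_1,a^i_2,\ldots]$ with all $a^i_n\geq2$. Slit three unit square tori along segments of slope $\theta_i$ and of the same sufficiently small length. Rotate them so that the slits are vertical, and glue them cyclically. Let $X_t$ be the resulting ray.

The tori give one-holed tori $Y_i\subseteq S$ with boundary curves $\beta_i$, and the $\beta_i$ bound a pair of pants. The support of the vertical foliation consists of an ending lamination of each $Y_i$. Let $q^i_n$ be the denominator of the $n^{th}$ convergent of $\theta_i$, and let $\alpha_i(n)\in\C^0(Y_i)$ be the curve whose slope is that convergent. We need the following estimates.

\begin{theorem}[Lenzhen \cite{Len}; Mousley {\cite[Section 3]{Mou}}]\label{thm:slit}
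For $i=0,1,2$:
\begin{enumerate}
\item There are times $T^i_n=\frac12\log(q^i_nq^i_{n+1})+O(1)$ such that $d_{Y_i}(X_0,X_t)=n+O(1)$ for $t\in[T^i_{n-1},T^i_n]$. Also, $\pi_{Y_i}(X_t)$ converges to a point of $\partial\C(Y_i)$.
\item The curve $\beta_i$ belongs to the short marking of $X_t$ for all $t\geq0$, and $d_{Y_{\beta_i}}(X_0,X_t)=O(\log t)$ as $t\to\infty$.
\item $\Ext_{X_t}(\alpha_i(n))=O\big(e^{-2t}(q^i_n)^2+e^{2t}(q^i_{n+1})^{-2}\big)$, uniformly in $n$ and $t\geq0$.
\end{enumerate}
\end{theorem}

In statement 3 we have combined the bound of extremal length by squared flat length with the usual approximation property of convergents.

\begin{proof}[Proof of Theorem \ref{thm:empty}]
Take $a^0_n=2$, and $a^i_n=\lceil\exp(3i\cdot4^{n-1})\rceil$ for $i=1,2$. The recursion $q^i_n=a^i_nq^i_{n-1}+q^i_{n-2}$ gives
\[\log q^0_n=n\log(1+\sqrt2)+O(1),\qquad \log q^i_n=i\cdot4^n+O(1)\quad(i=1,2).\]
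Let $\mathcal Y$ consist of the three tori $Y_i$ and the three annuli $Y_{\beta_i}$. By Theorem \ref{thm:slit},
\begin{equation}\label{eq:rates}
d_{Y_0}(x_0,X_t)=\frac{t}{\log(1+\sqrt2)}+O(1),\qquad d_Y(x_0,X_t)=O(\log t)\quad\text{for }Y\in\mathcal Y\setminus\{Y_0\}.
\end{equation}

\noindent\textbf{Claim 1:} For each large $t$ there is an annulus $W_t$ disjoint from $Y_0$ with $d_{W_t}(x_0,X_t)\geq\frac23t-O(1)$.

Each large $t$ lies in $[\frac32\cdot4^n,\,3\cdot4^n]$ or in $[3\cdot4^n,\,6\cdot4^n]$ for some $n$. Take $i=1$ in the first case and $i=2$ in the second. Then both $t-\log q^i_n$ and $\log q^i_{n+1}-t$ are at least $t/3-O(1)$. So $\Ext_{X_t}(\alpha_i(n))=O(e^{-2t/3})$. Thus $X_t$ has height at least $\frac23t-O(1)$ in the horoball of $\alpha_i(n)$, while $x_0$ has uniformly bounded height.

\medskip
\noindent\textbf{Claim 2:} For each $W\notin\mathcal Y$, the ray has bounded projection to the space associated to $W$.

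If some $\beta_i$ projects to $W$, then the projection of the ray to $\C(W)$ is bounded, because $\beta_i$ lies in every short marking. Otherwise $W$ is an annulus with core in some $\C^0(Y_i)$. Then the projection to $\C(W)$ is bounded by the bounded geodesic image theorem \cite{MM2}, since $\pi_{Y_i}(X_t)$ converges to a point of $\partial\C(Y_i)$. Finally, a curve other than the $\beta_i$ crosses the vertical foliation. Its extremal length tends to infinity by (\ref{eq:minsky}) and (\ref{eq:vertical}), so the height in its horoball is bounded too.

\medskip
Now let $p\in\partial\T(S)$. We find a basic set centered at $p$ that misses $X_t$ for all large $t$. If the support of $p$ is not contained in $\mathcal Y$, then by Claim 2 we can choose the neighborhoods so that (N1) fails. Otherwise there are three cases.
\begin{itemize}
\item The support omits $Y_0$. Then (N3) eventually fails for $W=Y_0$, by (\ref{eq:rates}).
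\item The support contains $Y_0$ and another subsurface $Y$. Then $d_Y(x_0,X_t)/d_{Y_0}(x_0,X_t)\to0$, so (N2) eventually fails if $\epsilon<c_Y/c_{Y_0}$.
\item The support is $\{Y_0\}$. Then for small $\epsilon$, (N3) eventually fails for $W=W_t$, by Claim 1 and (\ref{eq:rates}).
\end{itemize}
So the ray has no accumulation point.
\end{proof}

\section{A compactification in which all rays converge}\label{sec:compact}

We return to arbitrary genus. Fix $o\in\T(S)$ and write $|X|=d(o,X)$. Let $B(X)$ be the closed ball about $X$ of radius $(1+|X|)/5$. We call a curve $\gamma$ \emph{unstretched at $X$} if
\[\Ext_X(\gamma)\leq e^{|X|}.\]
We say that a sequence $(X_n)$ \emph{ends at} $\Lambda\in\UML(S)$ in either of two cases:
\begin{itemize}
\item the $X_n$ go to infinity along a geodesic ray, with any basepoint, whose vertical foliation has support $\Lambda$;
\item $\Lambda\in\partial\C(S)$ and $\pi_S(X_n)\to\Lambda$.
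\end{itemize}
In both cases $|X_n|\to\infty$. The notion passes to subsequences and is equivariant under the extended mapping class group $\Mod^\pm(S)$.

Lemmas \ref{lem:ray}--\ref{lem:cone} determine which curves are unstretched near a sequence ending at $\Lambda$. Lemma \ref{lem:limits} turns this information into functions whose limits recover $\Lambda$, and Lemma \ref{lem:smooth} smooths these functions. The first lemma is well known, and we include a proof for completeness.

\begin{lemma}\label{lem:ray}
Let $(X_t,q_t)$ be a ray with vertical foliation $F$, and let $\gamma$ be a curve that does not cross $F$. Then $\Ext_{X_t}(\gamma)$ is bounded above. If $\gamma$ is a component of $|F|$, then $\Ext_{X_t}(\gamma)=O(e^{-2t})$. Otherwise, $1/\Ext_{X_t}(\gamma)=O(1+t)$.
\end{lemma}

\begin{proof}
If $\gamma$ is a component of $|F|$, it is the core of a vertical cylinder. The modulus of this cylinder in $X_t$ is a constant multiple of $e^{2t}$, which gives the bound.

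Suppose it is not a component. The flat geodesic representative $c$ of $\gamma$ has horizontal length $i(\gamma,F)=0$. So $c$ is a concatenation of vertical saddle connections, $\gamma$ is not the core of a flat cylinder, and $\ell_{q_t}(\gamma)=e^{-t}\ell_{q_0}(\gamma)$. Theorem \ref{thm:expanding} now gives $1/\Ext_{X_t}(\gamma)=O(1+t)$.

For the upper bound, take a small $r>0$. Let $\Gamma$ be the union of the zeros of $q_0$, the vertical saddle connections, and the open initial segments of length $r$ of the other vertical separatrices. Let $N$ be the union of the horizontal segments of length less than $r$ that start on $\Gamma$. This is an open set containing $c$, and it consists of disjoint flat strips attached to $\Gamma$. Contract these horizontal segments toward $\Gamma$ by the factor $e^{-2t}$. In the natural coordinates of $q_0$ and $q_t$, the resulting map is $x+iy\mapsto e^{-t}(x+iy)$. So it is a holomorphic map from $N\subseteq X_0$ to $X_t$, homotopic to the inclusion. By the Schwarz lemma, $\Hyp_{X_t}(\gamma)$ is at most the length of $c$ in the hyperbolic metric of $N$. Maskit's inequalities then bound $\Ext_{X_t}(\gamma)$.
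\end{proof}

For $X\neq o$, let $F_X$ be the vertical foliation of the ray from $o$ through $X$. By (\ref{eq:vertical}), we have $\Ext_o(F_X)=1$ and $\Ext_X(F_X)=e^{-2|X|}$.

\begin{lemma}\label{lem:filling}
Suppose $|X_n|\to\infty$, and let $\gamma_n$ be unstretched at $X_n$ for all large $n$. For $\lambda\in\partial\C(S)$, the following are equivalent:
\begin{enumerate}
\item $\gamma_n\to\lambda$;
\item every accumulation point of $(F_{X_n})$ has support $\lambda$;
\item $\pi_S(X_n)\to\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{eq:minsky}), $i(\gamma_n,F_{X_n})^2\leq e^{-|X_n|}\to0$. Let $\nu_n=\gamma_n/\sqrt{\Ext_o(\gamma_n)}$. Extremal lengths of curves in $o$ are bounded away from zero, so $i(\nu_n,F_{X_n})\to0$. Both $\nu_n$ and $F_{X_n}$ lie in the compact set $\{\Ext_o=1\}$. Along any subsequence on which both converge, the two limits do not cross. By (L2), one has support $\lambda$ exactly when the other does. Theorem \ref{thm:klarreich} now shows that 1 and 2 are equivalent.

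A curve of least extremal length in $X_n$ is unstretched for large $n$, by Theorem \ref{thm:bers}, and such a curve lies in $\pi_S(X_n)$. Applying the first equivalence to these curves shows that 2 and 3 are equivalent.
\end{proof}

\begin{lemma}\label{lem:cone}
Let $(X_n)$ end at $\Lambda$, and let $X_n'\in B(X_n)$.
\begin{enumerate}
\item If $\gamma_n$ are curves with $\Ext_{X_n}(\gamma_n)$ bounded, then $\gamma_n$ is unstretched at $X_n'$ for all large $n$.
\item If $\gamma_n$ is unstretched at $X_n'$ for all $n$, then no accumulation point of $(\gamma_n)$ in $\PML(S)$ crosses $\Lambda$. In particular, a fixed curve crossing $\Lambda$ is unstretched at $X_n'$ for only finitely many $n$.
\item The inequality $\Ext_{X_n'}(\gamma)\leq e^{-|X_n'|}$ holds for all large $n$ if the curve $\gamma$ is a component of $\Lambda$, and for only finitely many $n$ otherwise.
\end{enumerate}
\end{lemma}

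\begin{proof}
Put $t_n=|X_n|$. If the sequence lies on a ray, let $F_n$ be the vertical foliation of that ray. In the second case of the definition, let $F_n=F_{X_n}$. Either way, the $F_n$ lie in a compact subset of $\ML(S)\setminus\{0\}$, and $\Ext_{X_n}(F_n)=O(e^{-2t_n})$. All their accumulation points have support $\Lambda$; in the second case this is Lemma \ref{lem:filling}.

Since $X_n'\in B(X_n)$, inequality (\ref{eq:kerckhoff}) and the triangle inequality give
\begin{equation}\label{eq:cone}
\left|\log\frac{\Ext_{X_n'}(\nu)}{\Ext_{X_n}(\nu)}\right|\leq\frac25t_n+1\quad\text{for all }\nu\neq0,
\qquad \frac45t_n-1\leq|X_n'|\leq\frac65t_n+1.
\end{equation}
Statement 1 follows because $\frac25<\frac45$.

For statement 2, (\ref{eq:minsky}) and (\ref{eq:cone}) give
\[i(\gamma_n,F_n)^2\leq\Ext_{X_n'}(\gamma_n)\Ext_{X_n'}(F_n)=O\big(e^{\frac65t_n+\frac25t_n-2t_n}\big)\longrightarrow0.\]
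Normalize $\gamma_n$ as in the previous proof and pass to limits. Every accumulation point of $(\gamma_n)$ then has zero intersection number with a measured lamination whose support is $\Lambda$.

If $\gamma$ crosses $\Lambda$, statement 3 follows from statement 2. Otherwise $\Lambda\notin\partial\C(S)$, so the sequence lies on a ray and Lemma \ref{lem:ray} applies. If $\gamma$ is a component of $\Lambda$, then
\[\log\Ext_{X_n'}(\gamma)\leq-\tfrac85t_n+O(1),\]
which is eventually less than $-|X_n'|$. If it is not, then
\[\log\Ext_{X_n'}(\gamma)\geq-\tfrac25t_n-\log(1+t_n)-O(1),\]
which is eventually greater than $-|X_n'|$.
\end{proof}

We now define a countable family $\mathcal F$ of functions $\T(S)\to[0,1]$. Fix an enumeration of the curves of $S$. For each non-annular $Y$, let $\gamma_Y(X)$ be the first curve of $\C^0(Y)$ that is unstretched at $X$, if there is one.

Choose a countable set $\mathcal E_Y$ of continuous functions $\C^0(Y)\cup\partial\C(Y)\to[0,1]$ with this property: for every point $z$ and neighborhood $U$ of $z$, some $\varphi\in\mathcal E_Y$ has $\varphi(z)=1$ and vanishes outside $U$. This is possible because the space is separable and metrizable. The family $\mathcal F$ consists of the functions
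\[\Phi_{Y,\varphi}(X)=\begin{cases}\varphi(\gamma_Y(X))&\text{if $\gamma_Y(X)$ exists,}\\0&\text{otherwise,}\end{cases}
\qquad
\Phi_\gamma(X)=\begin{cases}1&\text{if }\Ext_X(\gamma)\leq e^{-|X|},\\0&\text{otherwise,}\end{cases}\]
where $Y$ is non-annular, $\varphi\in\mathcal E_Y$, and $\gamma$ is a curve.

We also assign to these functions values at each $\Lambda\in\UML(S)$. Set $\Phi_\gamma(\Lambda)=1$ if $\gamma$ is a component of $\Lambda$, and $\Phi_\gamma(\Lambda)=0$ otherwise. For $\Phi_{Y,\varphi}$ there are three mutually exclusive cases.
\begin{itemize}
\item[(I)] Some curve in $\C^0(Y)$ does not cross $\Lambda$. Set $\Phi_{Y,\varphi}(\Lambda)=\varphi(\delta)$, where $\delta$ is the first such curve.
\item[(II)] Some component $\lambda$ of $\Lambda$ is an ending lamination of $Y$. Set $\Phi_{Y,\varphi}(\Lambda)=\varphi(\lambda)$.
\item[(III)] Neither of these holds. Set $\Phi_{Y,\varphi}(\Lambda)=0$.
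\end{itemize}

\begin{lemma}\label{lem:limits}
If $(X_n)$ ends at $\Lambda$ and $X_n'\in B(X_n)$, then $\Phi(X_n')\to\Phi(\Lambda)$ for every $\Phi\in\mathcal F$. The values $\Phi(\Lambda)$, for $\Phi\in\mathcal F$, determine $\Lambda$.
\end{lemma}

\begin{proof}
For $\Phi_\gamma$, the convergence is Lemma \ref{lem:cone} part 3. Consider $\Phi_{Y,\varphi}$.

In case (I) the sequence lies on a ray. By Lemma \ref{lem:ray} and Lemma \ref{lem:cone} part 1, the curve $\delta$ is eventually unstretched at $X_n'$. The finitely many curves of $\C^0(Y)$ that precede it cross $\Lambda$, so eventually none of them is unstretched. Thus $\gamma_Y(X_n')=\delta$ for large $n$.

Suppose (I) fails. We claim that if $\nu\in\PML(Y)$ does not cross $\Lambda$, then we are in case (II) and $|\nu|=\lambda$. Let $\lambda'$ be a component of $|\nu|$. It is not a curve, since (I) fails. By (L1) it is an ending lamination of some $V\subseteq Y$, and by (L2), $\Lambda$ does not cross $\partial V$. So no boundary curve of $V$ lies in $\C^0(Y)$, which means that $V=Y$. Since (I) fails, $\Lambda$ meets the interior of $Y$. By (L2) again, $\lambda'$ is a component of $\Lambda$. This proves the claim.

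In case (III), the claim, Lemma \ref{lem:cone} part 2, and the compactness of $\PML(Y)$ show that $\gamma_Y(X_n')$ exists for only finitely many $n$. So $\Phi_{Y,\varphi}(X_n')=0$ for large $n$.

In case (II), either $Y=S$, or the sequence lies on a ray and the curves of $\partial Y$ have bounded extremal length by Lemma \ref{lem:ray}. Theorem \ref{thm:bers} and Lemma \ref{lem:cone} part 1 then show that $\gamma_Y(X_n')$ exists for large $n$. By Lemma \ref{lem:cone} part 2 and the claim, all accumulation points of these curves in $\PML(Y)$ have support $\lambda$. Theorem \ref{thm:klarreich} gives $\gamma_Y(X_n')\to\lambda$, and so $\Phi_{Y,\varphi}(X_n')\to\varphi(\lambda)$.

For the last statement, let $\Lambda\neq\Lambda'$. We may assume that some component $\lambda$ of $\Lambda$ is not a component of $\Lambda'$. If $\lambda$ is a curve, then $\Phi_\lambda$ distinguishes them. Otherwise $\lambda\in\partial\C(Y)$ for some $Y$. As a function of $\varphi$, the value $\Phi_{Y,\varphi}(\Lambda')$ is either zero or evaluation at a point other than $\lambda$. So some $\varphi\in\mathcal E_Y$ has $\Phi_{Y,\varphi}(\Lambda)=1$ and $\Phi_{Y,\varphi}(\Lambda')=0$.
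\end{proof}

The functions in $\mathcal F$ need not be continuous, so we replace each $\Phi$ with
\[\Phi^\flat(X)=\inf_{X'\in\T(S)}\left(\Phi(X')+\frac{5\,d(X,X')}{1+|X|}\right).\]

\begin{lemma}\label{lem:smooth}
For each $\Phi\in\mathcal F$ we have $0\leq\Phi^\flat\leq\Phi$ and
\begin{equation}\label{eq:slow}
|\Phi^\flat(X_1)-\Phi^\flat(X_2)|\leq\frac{6\,d(X_1,X_2)}{1+\min\{|X_1|,|X_2|\}}\quad\text{for all }X_1,X_2\in\T(S).
\end{equation}
If $(X_n)$ ends at $\Lambda$, then $\Phi^\flat(X_n)\to\Phi(\Lambda)$.
\end{lemma}

\begin{proof}
In the infimum, a point outside $B(X)$ contributes more than $1$, while $X$ itself contributes $\Phi(X)\leq1$. So the infimum may be taken over $B(X)$, and
\[\inf_{B(X)}\Phi\leq\Phi^\flat(X)\leq\Phi(X).\]
Together with Lemma \ref{lem:limits}, this gives the first and last statements.

For $X'\in B(X_1)$ we have
\begin{align*}
\frac{5d(X_2,X')}{1+|X_2|}-\frac{5d(X_1,X')}{1+|X_1|}
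&\leq\frac{5d(X_1,X_2)}{1+|X_2|}+\frac{5d(X_1,X')}{1+|X_1|}\cdot\frac{|X_1|-|X_2|}{1+|X_2|}\\
&\leq\frac{6d(X_1,X_2)}{1+|X_2|}.
\end{align*}
Taking the infimum over $X'$ shows that $\Phi^\flat(X_2)-\Phi^\flat(X_1)$ obeys the same bound. Exchanging $X_1$ and $X_2$ gives (\ref{eq:slow}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Let $I=\mathcal F\times\Mod^\pm(S)$, which is countable. Let $\T(S)\cup\{\infty\}$ be the one-point compactification, and define
\[\iota\colon\T(S)\to(\T(S)\cup\{\infty\})\times[0,1]^I,\qquad \iota(X)=\Big(X,\ \big(\Phi^\flat(hX)\big)_{(\Phi,h)\in I}\Big).\]
The target is compact and metrizable. By (\ref{eq:slow}), $\iota$ is the graph of a continuous map. So it is an embedding with closed image in $\T(S)\times[0,1]^I$. Let $\That$ be the closure of the image, and let $\B$ be the set of its points with first coordinate $\infty$. Then $\That=\T(S)\sqcup\B$, and $\T(S)$ is open and dense. Define
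\[e(\Lambda)=\Big(\infty,\ \big(\Phi(h\Lambda)\big)_{(\Phi,h)\in I}\Big).\]
If $(X_n)$ ends at $\Lambda$, then $(hX_n)$ ends at $h\Lambda$. So Lemma \ref{lem:smooth} gives
\begin{equation}\label{eq:ends}
(X_n)\text{ ends at }\Lambda\quad\Longrightarrow\quad X_n\to e(\Lambda).
\end{equation}
By the theorem of Hubbard and Masur \cite{HM}, every $\Lambda$ is the support of the vertical foliation of some ray. Hence $e$ takes values in $\B$. It is injective by Lemma \ref{lem:limits}.

\medskip
\noindent\textbf{Proof of 1:} This is contained in (\ref{eq:ends}).

\medskip
\noindent\textbf{Proof of 2:} For fixed $h$ we have $|hX|=|X|+O(1)$. So $|X_n'|\to\infty$, and (\ref{eq:slow}) shows that $\Phi^\flat(hX_n)-\Phi^\flat(hX_n')\to0$ for each $(\Phi,h)\in I$.

\medskip
\noindent\textbf{Proof of 3:} An element $k\in\Mod^\pm(S)$ acts on the target of $\iota$ by the homeomorphism
\[\big(X,(u_{\Phi,h})\big)\mapsto\big(kX,(u_{\Phi,hk})\big).\]
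Both $\iota$ and $e$ are equivariant, so this action preserves $\That$ and extends the action on $\T(S)$. By the rigidity theorem of Eskin, Masur, and Rafi \cite{EMR} and of Bowditch \cite{Bow}, every quasi-isometry $\psi$ of $\T(S)$ is at bounded distance from some $k\in\Mod^\pm(S)$. By part 2, we may take $\partial\psi=k|_{\B}$.

\medskip
\noindent\textbf{Proof of 4:} All ending laminations of $Y$ cross the same curves. So, as a function of $\lambda\in\partial\C(Y)$, the coordinate $\Phi(h\lambda)$ is constant unless $\Phi=\Phi_{hY,\varphi}$ for some $\varphi$, in which case it is $\varphi(h\lambda)$. Thus $e$ is continuous on $\partial\C(Y)$. The functions in $\mathcal E_Y$ occur among the coordinates and determine the topology, so $e$ is an embedding there.

Let $\lambda\in\partial\C(S)$. If $\pi_S(X_n)\to\lambda$, then $X_n\to e(\lambda)$ by (\ref{eq:ends}). Conversely, suppose $X_n\to e(\lambda)$. Given a neighborhood $U$ of $\lambda$, choose $\varphi\in\mathcal E_S$ that equals $1$ at $\lambda$ and vanishes outside $U$. Then
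\[\Phi_{S,\varphi}(X_n)\geq\Phi_{S,\varphi}^\flat(X_n)\longrightarrow1,\]
so $\gamma_S(X_n)\in U$ for large $n$. Hence $\gamma_S(X_n)\to\lambda$, and Lemma \ref{lem:filling} gives $\pi_S(X_n)\to\lambda$.

\medskip
\noindent\textbf{Proof of 5:} A pseudo-Anosov class $h$ is loxodromic on $\C(S)$ \cite{MM1}. Let $\lambda^+$ and $\lambda^-$ be its attracting and repelling points. Let $z_n$ lie in a compact subset of $\That\setminus\{e(\lambda^-)\}$, and let $k_n\to\infty$. We must show that $h^{k_n}z_n\to e(\lambda^+)$.

Fix a metric on $\That$. Choose $X_n\in\T(S)$ within $1/n$ of $z_n$ such that $h^{k_n}X_n$ is within $1/n$ of $h^{k_n}z_n$. No subsequence of $(X_n)$ tends to $e(\lambda^-)$. By part 4, no subsequence of $\pi_S(X_n)$ tends to $\lambda^-$. Since $h$ is loxodromic, $h^{k_n}\pi_S(X_n)\to\lambda^+$. Part 4 then gives $h^{k_n}X_n\to e(\lambda^+)$, and so $h^{k_n}z_n\to e(\lambda^+)$.
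\end{proof}

\end{document}
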